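\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,a4wide,enumerate,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\let\rho\varrho
\let\epsilon\varepsilon

\title[The projected image of a constraint map]{Optimal regularity of the
projected image of a constraint map close to singularities of the free
boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the projection of a constraint map onto the boundary of the
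constraint is of class $C^{2,1}$ in every dimension. This is optimal, and it
settles the case of singular free boundary points in dimension $N\ge3$, left
open by Figalli, Kim and Shahgholian. The proof rests on an estimate for the
scalar obstacle problem that is uniform across the singular set. The method
also shows that the free boundary has locally finite area when the
coefficient is positive and merely H\"older continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Variational problems in geometry and mechanics often restrict the values that
a map may take: an elastic body has to avoid a rigid one, and a shortest path
has to go round an obstacle. A \emph{free boundary} forms where the map leaves
the boundary of the admissible region. The basic model is the Dirichlet energy
among maps from an open set $\Omega\subset\R^N$ into $\overline M$, where
$M\subset\R^m$ is an open set with smooth boundary. Its Euler--Lagrange system
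is
\begin{equation}\label{eq:system}
u(\Omega)\subset\overline M,\qquad
\Delta u=0\ \text{ a.e. in }\{u\in M\},\qquad
\Delta u\perp\partial M\ \text{ a.e. in }\{u\in\partial M\}.
\end{equation}
We call $u$ a \emph{constraint map} if it belongs to $W^{2,p}_{\loc}$ for all
$p<\infty$ and solves \eqref{eq:system}. Local minimizers are constraint maps
near every point of continuity (cf. F. Duzaar \cite{Du}, F. Duzaar and
M. Fuchs \cite{DF}, and \cite{FKS}).

Let $\cN$ be a tubular neighborhood of $\partial M$ in which the signed
distance $d_M$, positive in $M$, and the nearest point projection $\Pi$ onto
$\partial M$ are smooth. In $u^{-1}(\cN)$ a constraint map splits into its
\emph{distance part} $w:=d_M\circ u$ and its \emph{projected image}
$V:=\Pi\circ u$. The distance part solves the obstacle problem
\begin{equation}\label{eq:obstacle}
\Delta w=f\chi_{\{w>0\}},\qquad w\ge0,
\end{equation}
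with a coefficient $f$ that may vanish or change sign. We write $\cC:=\{w=0\}$
for the \emph{coincidence set} and $\Gamma:=\partial\{w>0\}$ for the free
boundary. Where $f>0$, the theory of L. Caffarelli \cite{C77,C98} divides
$\Gamma$ into regular and singular points. The singular set can be complicated
(cf. D. Schaeffer \cite{Sch}), and much is now known about its structure and
its instability (cf. A. Figalli and J. Serra \cite{FS}, A. Figalli,
X. Ros-Oton and J. Serra \cite{FRS}, S. Kim \cite{Kim}).

The projected image is smoother than $u$, and its study was begun by
A. Figalli, S. Kim and H. Shahgholian \cite{FKS}. They proved that $D^3V$ has
bounded mean oscillation, that $V$ is of class $C^{2,1}$ near regular points,
and that no better class is possible. At singular points they obtained
$C^{2,1}$-regularity in dimension $N=2$. As far as we know, the question has
remained open for $N\ge3$.

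\subsection{The projected image close to singularities}

The answer is affirmative at every free boundary point.

\begin{mainthm}
Let $N\ge2$, let $M\subset\R^m$ be an open set with smooth boundary, and let
$u$ be a constraint map in $\Omega\subset\R^N$. Then
\[
V=\Pi\circ u\in C^{2,1}_{\loc}\big(u^{-1}(\cN)\big).
\]
\end{mainthm}

Neither convexity of the constraint nor non-degeneracy of $u$ is assumed. The
Main Theorem follows from a result on the scalar problem. To state it we set
\[
\beta(x,r):=\min_H\frac{|B_r(x)\cap(\cC\,\triangle\,H)|}{|B_r|},
\]
where $H$ ranges over $\emptyset$, $\R^N$ and the half-spaces whose boundary
contains $x$.

\begin{thm}\label{thm:scalar}
Let $\alpha\in(0,1)$, let $f\in C^{0,\alpha}(B_1)$ be of arbitrary sign, and
let $w$ solve \eqref{eq:obstacle} in $B_1$. Then the following hold.
\begin{enumerate}[(i)]
\item For every $x\in B_{1/2}$,
\[
|f(x)|\int_0^{1/8}\beta(x,r)\,\frac{dr}{r}
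\le C(N,\alpha)\,\|f\|_{C^{0,\alpha}(B_1)}.
\]
\item Let $\kappa\in L^\infty(\partial B_1)$ be even and of mean zero, and let
$K(y):=\kappa(y/|y|)|y|^{-N}$. For every $x\in B_{1/2}$ and $s\in(0,1/8)$,
\[
\bigg|\int_{s<|y|<1/8}K(y)\,\Delta w(x+y)\,dy\bigg|
\le C(N,\alpha)\,\|\kappa\|_{L^\infty}\|f\|_{C^{0,\alpha}(B_1)}.
\]
\item If $f\ge c_0>0$, then for every $t\in(0,1)$ the set
$\Gamma\cap B_{1/2}$ can be covered by $Ct^{1-N}$ balls of radius $t$, where
$C$ depends only on $N$, $\alpha$, $c_0$ and $\|f\|_{C^{0,\alpha}(B_1)}$. In
particular $\mathcal H^{N-1}(\Gamma\cap B_{1/2})<\infty$.
\end{enumerate}
\end{thm}

\begin{rem}[Optimality]
Let $M=\R^2\setminus\overline{B_1}$, and let $u(x)=(\cos x_1,\sin x_1)$ for
$x_1\le0$ and $u(x)=(1,x_1)$ for $x_1>0$. The polar angle of $V$ equals $x_1$
on one side and $\arctan x_1$ on the other, so $V\notin C^3$. In (ii) the
kernel has to be even, as the solution $\max(x_1,0)^2/2$ shows.
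\end{rem}

\begin{rem}[Earlier results on the scalar problem]
For the kernels of the second order Riesz transforms, (ii) corresponds to the
classical $C^{1,1}$-regularity of $w$. The Main Theorem needs the transforms
of order four. The bounds on the size of the free boundary due to H. Brezis
and D. Kinderlehrer \cite{BK} and to L. Caffarelli \cite{C81} differentiate
the equation, and so require a derivative of $f$. For H\"older coefficients we
know of no earlier bound for the area of the regular part near singular
points.
\end{rem}

\begin{rem}[The method and its sources]
The guiding idea is due to S. Eberle, H. Shahgholian and G. S. Weiss
\cite[Lemma 3.1 and Proposition 3.2]{ESW}. They blow up with \emph{moving
centers}, at a scale selected by the density of $\cC$, and show that the
polynomial of the nearby singular point is still visible just above that
scale. Their proof uses the Alt--Caffarelli--Friedman formula, for Lipschitz
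coefficients, and gives no control on sums over scales. Proposition
\ref{prop:thin} below is a summable version. We obtain it from a smoothed
trace norm of the averaged Hessian, which is almost monotone while $\cC$ is
thin and yet almost constant.

Following a quadratic part of the solution from scale to scale is a technique
of \cite{ASW,ALS}. The favorable sign of a quadratic test function on $\cC$ is
familiar, at a fixed singular point, from \cite{Mo03,FS}. The trace norm plays
the role of the matrix lemma \cite[Lemma 14]{C98}, which is used in
\cite{ESW}. The cancellation of even kernels on half-spaces is exploited as in
\cite{BC,MOV}.
\end{rem}

We expect Theorem \ref{thm:scalar} to remain true for Dini continuous
coefficients.

\section{Notation and known results}

We write $B_r(x)$ for the open ball in $\R^N$ and omit the center when it is
$0$. Lebesgue measure is denoted by $|\cdot|$ and averages by $\fint$. For
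symmetric matrices we set $\langle A,S\rangle:=\tr(AS)$ and
$|A|^2:=\langle A,A\rangle$. The H\"older seminorm is $[f]_\alpha$, and
$\|f\|_{C^{0,\alpha}}:=\sup|f|+[f]_\alpha$. Unless stated otherwise, $C$
depends only on $N$ and $\alpha$.

Solutions of \eqref{eq:obstacle} belong to $W^{2,p}_{\loc}$ for all
$p<\infty$. Thus $\nabla w=0$ on $\cC$ and $D^2w=0$ a.e. on $\cC$. The
functions $\max(y\cdot e,0)^2/2$ with $|e|=1$ are called half-space solutions.

\begin{defn}[Normalized solutions]
The class $\cP$ consists of the solutions of \eqref{eq:obstacle} in $B_2$ with
$0\in\Gamma$, $f(0)=1$ and $[f]_\alpha\le1/4$. For $w\in\cP$ and $0<r\le1$ we
set
\[
w_r(y):=\frac{w(ry)}{r^2},\qquad
\theta(r):=\fint_{B_r}\chi_\cC,\qquad
\sigma(r):=\fint_{\partial B_r}\chi_\cC,
\]
and
\[
Q(r):=\fint_{B_r}D^2w+\frac1N\Big(1-\fint_{B_r}\Delta w\Big)I.
\]
\end{defn}

Note that $f\ge1/2$, $w_r\in\cP$ and $\tr Q(r)=1$. The function $\theta$ is
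locally Lipschitz, and
\begin{equation}\label{eq:theta}
r\theta'(r)=N\big(\sigma(r)-\theta(r)\big)\quad\text{for a.e. }r.
\end{equation}

The next proposition is standard (cf. \cite{C98,PSU}, and \cite{ALS} for
coefficients of arbitrary sign).

\begin{prop}[Regularity and compactness]\label{prop:compact}
Solutions of \eqref{eq:obstacle} with $f\in C^{0,\alpha}$ belong to
$C^{1,1}_{\loc}$. If $w\in\cP$, then $|D^2w|\le C$ in $B_1$ and
$\sup_{B_r}w\ge r^2/(4N)$ for $r\le1$.

Consequently, if $w^k\in\cP$ and $r_k\to0$, then a subsequence of $w^k_{r_k}$
converges in $C^1_{\loc}(\R^N)$, and weakly-$*$ in $W^{2,\infty}_{\loc}$, to a
function $W$ with
\begin{equation}\label{eq:global}
\Delta W=\chi_{\{W>0\}},\quad W\ge0,\quad |D^2W|\le C\quad\text{in }\R^N,
\qquad 0\in\partial\{W>0\}.
\end{equation}
\end{prop}

We shall use the theory of regular points in the following form. Both parts go
back to \cite{C77,C98}; for (ii) with H\"older coefficients see
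\cite{We,Bl,Mo09}.

\begin{prop}[Regular points]\label{prop:regular}
\mbox{}
\begin{enumerate}[(i)]
\item Every solution $W$ of \eqref{eq:global} is convex. If $|\{W=0\}|>0$,
then $W_s$ converges locally uniformly to a half-space solution as $s\to0$.
\item There are $\epsilon_0,c_1,\gamma\in(0,1)$, depending only on $N$ and
$\alpha$, with the following property. Call $w\in\cP$ \emph{flat} if
$[f]_\alpha\le\epsilon_0$ and $|w-h|\le\epsilon_0$ in $B_1$ for some
half-space solution $h$. If $w$ is flat, then after a rotation
\[
\cC\cap B_{c_1}=\{y\in B_{c_1}:y_N\le\varphi(y_1,\dots,y_{N-1})\},
\]
where $\varphi(0)=0$, $\nabla\varphi(0)=0$ and
$\|\varphi\|_{C^{1,\gamma}}\le1/c_1$.
\end{enumerate}
\end{prop}

\begin{rem}[Even multipliers]\label{rem:multiplier}
Let $T$ be a Fourier multiplier whose symbol is even, homogeneous of degree
$0$ and smooth away from the origin. Then for $F\in L^2(\R^N)$ and a.e. $x$,
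\[
TF(x)=c_TF(x)+\lim_{s\to0}\int_{|y|>s}K(y)F(x+y)\,dy,
\]
where $c_T$ is a constant and $K$ is a kernel as in Theorem
\ref{thm:scalar} (ii), with $\kappa$ smooth (cf. \cite[Chapters II and
III]{St}).
\end{rem}

\section{Main part}

The first lemma describes a solution at the small scales where $\cC$ is thin
and at those where it is thick. Its constants are uniform in $\cP$, which is
what allows the center to move along the free boundary.

\begin{lem}\label{lem:alternative}
\mbox{}
\begin{enumerate}[(i)]
\item For every $\delta>0$ there is $\epsilon\in(0,1)$ such that, if
$w\in\cP$, $0<r\le\epsilon$ and $\theta\le\epsilon$ on $[r,1]$, then
\begin{equation}\label{eq:thin}
Q(r)\ge-\delta I,\qquad\text{and}\qquad
|Q(r)\omega|\le\delta\ \text{ whenever }|\omega|=1\text{ and }r\omega\in\cC.
\end{equation}
\item For every $\epsilon\in(0,1)$ there are $r_0,c\in(0,1)$ such that, if
$w\in\cP$, $0<r\le r_0$ and $\theta(r)\ge\epsilon$, then $w_s$ is flat for
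some $s\in[cr,r]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that the claim fails for $\epsilon=1/k$, with $w^k\in\cP$ and
$r_k\le1/k$. Let $W$ be a limit of $W^k:=w^k_{r_k}$ as in Proposition
\ref{prop:compact}. For each fixed $R\ge1$ and large $k$ we have
$\theta^k(Rr_k)\le1/k$, so $\Delta W^k\to1$ in $L^1(B_R)$. Hence
$\Delta W\equiv1$. Since $D^2W$ is bounded, Liouville's theorem gives
$W(y)=\frac12y\cdot Ay$ with $A\ge0$ and $\tr A=1$.

The weak convergence of the Hessians yields $Q^k(r_k)\to A$. Thus the first
inequality in \eqref{eq:thin} holds for large $k$. If $W^k(\omega_k)=0$ with
$|\omega_k|=1$, then $\nabla W^k(\omega_k)=0$, and therefore $A\omega_k\to0$.
So the second inequality holds for large $k$ as well, a contradiction.

(ii) Suppose that the claim fails for $r_0=c=1/k$, with $w^k\in\cP$ and
$r_k\le1/k$, and let $W$ be a limit of $W^k$ as before. We have
$\limsup_k\chi_{\{W^k=0\}}\le\chi_{\{W=0\}}$ pointwise, so Fatou's lemma gives
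$|\{W=0\}\cap B_1|\ge\epsilon|B_1|$. By Proposition \ref{prop:regular} (i)
there are $s_0\in(0,1)$ and a half-space solution $h$ such that
$|W_{s_0}-h|\le\epsilon_0/2$ in $B_1$. For large $k$ the function
$w^k_{s_0r_k}$ is then flat and $s_0\ge1/k$, a contradiction.
\end{proof}

Next we compute how $Q$ changes with the scale.

\begin{lem}\label{lem:drift}
Let $w\in\cP$. Then $Q$ is locally Lipschitz on $(0,1]$, and for a.e. $r$
\begin{equation}\label{eq:drift}
rQ'(r)=\fint_{\partial B_1}(I-N\omega\otimes\omega)\,\chi_\cC(r\omega)\,d\omega
+E(r),\qquad |E(r)|\le Cr^\alpha.
\end{equation}
\end{lem}

\begin{proof}
Let $\Psi_r$ be the Newtonian potential with
$\Delta\Psi_r=\chi_{B_r}/|B_r|$. Writing $\omega=y/|y|$, we have
\[
D^2\Psi_r=\frac{I}{N|B_r|}\ \text{ in }B_r,\qquad
D^2\Psi_r=\frac{I-N\omega\otimes\omega}{N|B_1|\,|y|^N}\ \text{ outside }B_r.
\]
For $0<s<r\le1$ the function $\psi:=\Psi_r-\Psi_s$ is of class $C^{1,1}$ and
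vanishes outside $B_r$. Integration by parts gives
\[
\fint_{B_r}D^2w-\fint_{B_s}D^2w=\int D^2w\,\Delta\psi=\int\Delta w\,D^2\psi.
\]
Taking trace-free parts we obtain
\[
Q(r)-Q(s)=-\int_s^r\fint_{\partial B_1}
(I-N\omega\otimes\omega)\,\Delta w(t\omega)\,d\omega\,\frac{dt}{t}.
\]
Now insert $\Delta w=1-\chi_\cC+(f-1)\chi_{\{w>0\}}$. The constant contributes
nothing, because $I-N\omega\otimes\omega$ has mean zero. The last term gives
$E$.
\end{proof}

The following proposition is the heart of the proof. However many consecutive
scales are thin, their densities have a small sum and the quadratic part of
$w$ hardly changes.

\begin{prop}\label{prop:thin}
For every $\tau\in(0,1)$ there is $\epsilon\in(0,1)$ with the following
property. Let $w\in\cP$, and let $\rho$ be the largest $r\in(0,1]$ with
$\theta(r)\ge\epsilon$, where $\rho:=0$ if there is none. If $\rho<\epsilon$,
then
\begin{equation}\label{eq:sum}
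\int_\rho^\epsilon\theta(r)\,\frac{dr}{r}\le\tau,\qquad
\int_\rho^\epsilon|Q'(r)|\,dr\le\tau,
\end{equation}
and there is a unit vector $e$ such that
\begin{equation}\label{eq:cone}
|y\cdot e|\le\tau|y|\quad\text{for all }y\in\cC\text{ with }
\rho<|y|\le\epsilon.
\end{equation}
\end{prop}

\begin{proof}
Let $\delta\in(0,1)$ be small, to be fixed at the end. Take $\epsilon$ from
Lemma \ref{lem:alternative} (i), and decrease it so that
$\epsilon^\alpha\le\delta$. Then \eqref{eq:thin} holds for all
$r\in(\rho,\epsilon]$. We consider only such $r$, and set
\[
\Phi(r):=\tr\big(Q(r)^2+\delta I\big)^{1/2},\qquad
S(r):=\big(Q(r)^2+\delta I\big)^{-1/2}Q(r).
\]
By the chain rule, $\Phi'=\langle S,Q'\rangle$ a.e. Moreover $|S|\le\sqrt N$.

\smallskip
\noindent\textbf{Step 1.} \emph{$\Phi$ is almost constant.}\\
The eigenvalues $\lambda_i$ of $Q(r)$ satisfy $\lambda_i\ge-\delta$ and
$\sum_i\lambda_i=1$. Hence $1\le\sum_i|\lambda_i|\le1+2N\delta$, and
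\begin{equation}\label{eq:pinch}
1\le\Phi(r)\le1+3N\sqrt\delta.
\end{equation}

\noindent\textbf{Step 2.} \emph{$\Phi$ is almost monotone.}\\
The eigenvalues of $S(r)$ are $\lambda_i/\sqrt{\lambda_i^2+\delta}$, and all
of them are at least $-\sqrt\delta$. The largest $\lambda_i$ is at least
$1/N$. Therefore
\[
\tr S(r)\ge(1+N^2\delta)^{-1/2}-N\sqrt\delta.
\]
If $|\omega|=1$ and $r\omega\in\cC$, then \eqref{eq:thin} gives
\[
|S(r)\omega|\le\delta^{-1/2}|Q(r)\omega|\le\sqrt\delta.
\]
For $\delta$ small, depending only on $N$, we conclude that for all these
$\omega$
\[
\langle S(r),I-N\omega\otimes\omega\rangle
=\tr S(r)-N\,\omega\cdot S(r)\omega\ge\frac12.
\]
By \eqref{eq:drift} it follows that
\[
r\Phi'(r)\ge\frac12\sigma(r)-Cr^\alpha
\quad\text{for a.e. }r\in(\rho,\epsilon).
\]
Integrating, and using \eqref{eq:pinch} and $\epsilon^\alpha\le\delta$, we
arrive at
\begin{equation}\label{eq:sigma}
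\int_\rho^\epsilon\sigma(r)\,\frac{dr}{r}\le C\sqrt\delta.
\end{equation}

\noindent\textbf{Step 3.} \emph{Conclusion.}\\
On $(\rho,\epsilon]$ we have $0\le\theta\le\epsilon\le\delta$. So
\eqref{eq:theta} and \eqref{eq:sigma} give
\[
\int_\rho^\epsilon\theta(r)\,\frac{dr}{r}
\le\int_\rho^\epsilon\sigma(r)\,\frac{dr}{r}+\frac{\epsilon}{N}
\le C\sqrt\delta.
\]
Similarly, \eqref{eq:drift} and \eqref{eq:sigma} give
$\int_\rho^\epsilon|Q'|\,dr\le C\sqrt\delta$.

Let $e$ be a unit eigenvector for the largest eigenvalue of $Q(\epsilon)$,
which is at least $1/N$. If $r\omega\in\cC$ with $|\omega|=1$ and
$\rho<r\le\epsilon$, then
\[
\frac{|\omega\cdot e|}{N}\le|Q(\epsilon)\omega|
\le|Q(r)\omega|+|Q(\epsilon)-Q(r)|\le C\sqrt\delta.
\]
Choosing $\delta$ small in terms of $\tau$, $N$ and $\alpha$ finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Throughout the proof, $\epsilon$ is the constant of Proposition
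\ref{prop:thin} for $\tau=1/4$. The constants $r_0$ and $c$ are those of Lemma
\ref{lem:alternative} (ii) for the density $6^{-N}\epsilon$. All three depend
only on $N$ and $\alpha$. In (i) and (ii) we may divide $w$ and $f$ by a
constant and assume that $\|f\|_{C^{0,\alpha}(B_1)}\le1$.

\smallskip
\noindent\textbf{(i) \emph{Summation over all scales.}}\\
\textbf{Step 1.} \emph{Normalized solutions.}\\
We claim that every $w\in\cP$ satisfies
\begin{equation}\label{eq:normalized}
\int_0^1\beta(0,r)\,\frac{dr}{r}\le C.
\end{equation}
Apply Proposition \ref{prop:thin} to $w_{r_0}$, and let $\rho_0$ be $r_0$
times the resulting radius $\rho$. The choice $H=\emptyset$ shows that
$\beta(0,r)\le\theta(r)\le1$. Hence
\[
\int_{\rho_0}^1\beta(0,r)\,\frac{dr}{r}
\le\frac14+\log\frac1{\epsilon r_0}.
\]
This holds by \eqref{eq:sum} if $\rho<\epsilon$, and trivially otherwise. If
$\rho_0=0$ we are done.

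If $\rho_0>0$, then $\theta(\rho_0)\ge\epsilon$ and $\rho_0\le r_0$. By Lemma
\ref{lem:alternative} (ii), $w_s$ is flat for some $s\in[c\rho_0,\rho_0]$.
Proposition \ref{prop:regular} (ii) gives $\beta(0,r)\le C(r/s)^\gamma$ for
$r\le c_1s$, so that
\[
\int_0^{\rho_0}\beta(0,r)\,\frac{dr}{r}\le C+\log\frac1{cc_1}.
\]
This proves \eqref{eq:normalized}.

\smallskip
\noindent\textbf{Step 2.} \emph{Centers on the free boundary.}\\
We return to a solution in $B_1$ and claim that
\begin{equation}\label{eq:onGamma}
|f(x)|\int_0^{1/4}\beta(x,r)\,\frac{dr}{r}\le C
\quad\text{for all }x\in\Gamma\cap B_{5/8}.
\end{equation}
We may assume that $f(x)\ne0$. Let $r_x:=\frac18(|f(x)|/4)^{1/\alpha}$. Then
$B_{2r_x}(x)\subset B_1$, and $|f-f(x)|\le|f(x)|/4$ in that ball. If $f(x)$
were negative, $w$ would be superharmonic there with a minimum at $x$. It
would then vanish identically near $x$, contradicting $x\in\Gamma$. So
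$f(x)>0$, and
\[
\frac{w(x+r_x\,\cdot)}{f(x)\,r_x^2}\in\cP.
\]
By \eqref{eq:normalized} and $\beta\le1$, the left-hand side of
\eqref{eq:onGamma} is at most
\[
f(x)\Big(C+\log\frac1{r_x}\Big)\le Cf(x)\big(1+|\log f(x)|\big)\le C.
\]

\noindent\textbf{Step 3.} \emph{Arbitrary centers.}\\
Let $x\in B_{1/2}\setminus\Gamma$ and $\ell:=\dist(x,\Gamma)$. For
$r\le\min(\ell,1/8)$ the ball $B_r(x)$ lies either in $\cC$ or in $\{w>0\}$,
so $\beta(x,r)=0$. We may therefore assume that $\ell<1/8$. Choose
$x^*\in\Gamma$ with $|x-x^*|=\ell$.

Let $\ell<r\le1/8$. Then $B_r(x)\subset B_{2r}(x^*)$. Translating a half-space
by $x-x^*$ changes its intersection with $B_r(x)$ by a set of measure at most
$C\ell r^{N-1}$. Thus
\[
\beta(x,r)\le2^N\beta(x^*,2r)+C\,\frac{\ell}{r}.
\]
Since $|f(x)|\le|f(x^*)|+\ell^\alpha$ and $\beta\le1$, we obtain
\[
|f(x)|\,\beta(x,r)
\le2^N|f(x^*)|\,\beta(x^*,2r)+C\,\frac{\ell}{r}+\ell^\alpha.
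\]
We integrate against $dr/r$ over $(\ell,1/8)$ and apply \eqref{eq:onGamma} at
$x^*$. As $\ell^\alpha|\log\ell|\le C$, this proves (i).

\smallskip
\noindent\textbf{(ii) \emph{Even singular integrals.}}\\
We may assume that $|\kappa|\le1$. For a.e. $y\in B_{1/8}$,
\[
\big|\Delta w(x+y)-f(x)\big(1-\chi_\cC(x+y)\big)\big|\le|y|^\alpha,
\]
and $|K(y)||y|^\alpha$ is integrable in $B_{1/8}$. Since $K$ has mean zero on
spheres, it suffices to bound
\[
|f(x)|\,\bigg|\int_{s<|y|<1/8}K(y)\,\chi_\cC(x+y)\,dy\bigg|.
\]
Since $K$ is also even, the function $K(y)\chi_H(x+y)$ has integral zero over
every annulus centered at $0$, for each $H$ in the definition of $\beta$.
Consequently, for $r/2\le r'<r\le1/8$,
\[
\bigg|\int_{r'<|y|<r}K(y)\,\chi_\cC(x+y)\,dy\bigg|\le C\beta(x,r).
\]
We sum over $r=2^{-j}$, $j\ge3$. As $\beta(x,r)\le2^N\beta(x,\tilde r)$ for
$r\le\tilde r\le2r$, we have
\[
\sum_{j\ge3}\beta(x,2^{-j})\le1+C\int_0^{1/8}\beta(x,r)\,\frac{dr}{r},
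\]
and (ii) follows from (i).

\smallskip
\noindent\textbf{(iii) \emph{The area of the free boundary.}}\\
Here constants may also depend on $c_0$ and $\|f\|_{C^{0,\alpha}}$. Choose
$r_2\le1/16$, depending only on these quantities, such that
\[
w^{x,r}:=\frac{w(x+r\,\cdot)}{f(x)\,r^2}\in\cP
\quad\text{for all }x\in\Gamma\cap B_{3/4}\text{ and }r\le r_2.
\]
Let $r_1:=r_0r_2/6$. It suffices to consider $t\le r_1$.

For $x\in\Gamma\cap B_{1/2}$ apply Proposition \ref{prop:thin} to $w^{x,r_1}$.
Let $\rho(x)$ be $r_1$ times the resulting radius. Let $e(x)$ be the vector in
\eqref{eq:cone}, chosen arbitrarily if $\rho(x)\ge\epsilon r_1$. We split
$\Gamma\cap B_{1/2}$ into at most $C$ sets $G$ of diameter at most
$\epsilon r_1$, on each of which $|e(x)-e|\le1/4$ for some fixed unit vector
$e$.

Fix such a set $G$. By Vitali's lemma there are finitely many $x_i\in G$ such
that, with $s_i:=\max(\rho(x_i),t)\le r_1$, the balls $B_{s_i}(x_i)$ are
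disjoint and the balls $B_{5s_i}(x_i)$ cover $G$. For $i\ne j$ we have
\[
\rho(x_i)<s_i+s_j\le|x_i-x_j|\le\epsilon r_1.
\]
So \eqref{eq:cone} applies and gives $|(x_i-x_j)\cdot e|\le\frac12|x_i-x_j|$.
The projections of the balls $B_{s_i/2}(x_i)$ onto $e^\perp$ are therefore
disjoint, whence
\begin{equation}\label{eq:packing}
\sum_is_i^{N-1}\le C.
\end{equation}

It remains to cover each $\Gamma\cap B_{5s_i}(x_i)$ by $C(s_i/t)^{N-1}$ balls
of radius $t$. This is trivial if $s_i=t$. Otherwise $s_i=\rho(x_i)>t$, and
$\cC$ has density at least $\epsilon$ in $B_{s_i}(x_i)$. For every
$z\in\Gamma\cap B_{5s_i}(x_i)$ it then has density at least $6^{-N}\epsilon$
in $B_{6s_i}(z)$. Since $z\in B_{3/4}$ and $6s_i\le r_0r_2$, we may apply
Lemma \ref{lem:alternative} (ii) to $w^{z,r_2}$. By Proposition
\ref{prop:regular} (ii), the set $\Gamma\cap B_{6cc_1s_i}(z)$ lies in a graph
with Lipschitz constant at most $1/c_1$. At most $C$ such balls cover
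$\Gamma\cap B_{5s_i}(x_i)$, and each piece of graph is covered by
$C(s_i/t)^{N-1}$ balls of radius $t$. Together with \eqref{eq:packing} this
proves (iii).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The statement is local, and \eqref{eq:system} is invariant under translations
and dilations of $x$. We may therefore assume that
$\overline{B_2}\subset u^{-1}(\cN)$, and it suffices to show that $D^3V$ is
bounded in $B_{1/2}$. We set $\nu:=\nabla d_M$ and $\alpha:=1/2$.

\smallskip
\noindent\textbf{Step 1.} \emph{The equations for $w$ and $V$} (cf.
\cite{FKS}).\\
By \eqref{eq:system}, $\Delta u=\lambda\,\nu(u)$ a.e., with a scalar function
$\lambda$ that vanishes in $\{w>0\}$. The chain rule gives
\[
\Delta w=\lambda+f,\qquad
f:=\sum_iD^2d_M(u)(\partial_iu,\partial_iu).
\]
Since $\Delta w=0$ a.e. in $\{w=0\}$, the function $w$ solves
\eqref{eq:obstacle}. The projection $\Pi$ is constant along normal lines, so
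$D\Pi(u)\nu(u)=0$ and
\begin{equation}\label{eq:V}
\Delta V=\mathcal G(u,Du):=\sum_iD^2\Pi(u)(\partial_iu,\partial_iu).
\end{equation}
As $u\in C^{1,\alpha}_{\loc}$, both $f$ and $\mathcal G(u,Du)$ belong to
$C^{0,\alpha}_{\loc}$. Hence $w\in C^{1,1}_{\loc}$ by Proposition
\ref{prop:compact}, and $V\in C^{2,\alpha}_{\loc}$ by Schauder's estimates.

Differentiating the identity $u=V+w\,\nu(V)$ twice, we find
\[
\partial_{ij}u=\nu(V)\,\partial_{ij}w+R_{ij},\qquad
R_{ij}\in C^{0,\alpha}_{\loc}.
\]
In particular $u\in C^{1,1}_{\loc}$. So $\Delta V$ is locally Lipschitz and
$V\in W^{3,p}_{\loc}$ for all $p<\infty$. We may thus differentiate
\eqref{eq:V}, which gives
\begin{equation}\label{eq:dV}
\Delta\,\partial_jV=\sum_ig_i\,\partial_{ij}w+q_j,\qquad
g_i,\,q_j\in C^{0,\alpha}_{\loc}.
\end{equation}
Here $g_i$ is the derivative of $\mathcal G$ with respect to the argument
$\partial_iu$, evaluated at $(u,Du)$ and applied to $\nu(V)$.

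\smallskip
\noindent\textbf{Step 2.} \emph{Reduction to an even singular integral.}\\
Fix $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ in $B_1$, and fix indices $a$,
$b$ and $j$. Set
\[
v:=\zeta w,\qquad \tilde g_i:=\zeta g_i,\qquad
F:=\sum_i\tilde g_i\,\partial_{ij}v+\zeta q_j.
\]
The function $F$ is bounded and compactly supported, and by \eqref{eq:dV} it
equals $\Delta\partial_jV$ in $B_1$. Let $T_{ab}$ be the multiplier with
symbol $\xi_a\xi_b/|\xi|^2$, and let $K_{ab}$ be its kernel. Then
$\partial_{abj}V-T_{ab}F$ is harmonic in $B_1$, and hence bounded in
$B_{1/2}$. The function $T_{ab}(\zeta q_j)$ is bounded because $\zeta q_j$ is
H\"older continuous. Furthermore,
\[
T_{ab}(\tilde g_i\,\partial_{ij}v)(x)
=\tilde g_i(x)\,T_{ab}(\partial_{ij}v)(x)
+\int K_{ab}(y)\big(\tilde g_i(x+y)-\tilde g_i(x)\big)\,
\partial_{ij}v(x+y)\,dy.
\]
The last integral is bounded, since $\tilde g_i$ is H\"older continuous and
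$\partial_{ij}v$ is bounded with compact support. So it only remains to bound
$T_{ab}(\partial_{ij}v)$ in $B_{1/2}$.

\smallskip
\noindent\textbf{Step 3.} \emph{Conclusion.}\\
We have $T_{ab}(\partial_{ij}v)=T(\Delta v)$, where $T$ is the multiplier with
the even symbol $\xi_a\xi_b\xi_i\xi_j/|\xi|^4$. Let $K$ be its kernel. Since
$v=w$ in $B_1$, Remark \ref{rem:multiplier} gives for a.e. $x\in B_{1/2}$
\[
T(\Delta v)(x)=c_T\,\Delta w(x)
+\lim_{s\to0}\int_{s<|y|<1/8}K(y)\,\Delta w(x+y)\,dy
+\int_{|y|\ge1/8}K(y)\,\Delta v(x+y)\,dy.
\]
The first and the third term are bounded because $\Delta v$ is bounded with
compact support. The second term is bounded by Theorem \ref{thm:scalar} (ii).
Thus $D^3V\in L^\infty(B_{1/2})$, and $V\in C^{2,1}(B_{1/2})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALS} J.~Andersson, E.~Lindgren, and H.~Shahgholian.
Optimal regularity for the no-sign obstacle problem.
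{\em Comm. Pure Appl. Math.}, 66:245--262, 2013.

\bibitem{ASW} J.~Andersson, H.~Shahgholian, and G.~S. Weiss.
Uniform regularity close to cross singularities in an unstable free boundary
problem. {\em Comm. Math. Phys.}, 296:251--270, 2010.

\bibitem{BC} A.~L. Bertozzi and P.~Constantin.
Global regularity for vortex patches.
{\em Comm. Math. Phys.}, 152:19--28, 1993.

\bibitem{Bl} I.~Blank.
Sharp results for the regularity and stability of the free boundary in the
obstacle problem. {\em Indiana Univ. Math. J.}, 50:1077--1112, 2001.

\bibitem{BK} H.~Brezis and D.~Kinderlehrer.
The smoothness of solutions to nonlinear variational inequalities.
{\em Indiana Univ. Math. J.}, 23:831--844, 1974.

\bibitem{C77} L.~A. Caffarelli.
The regularity of free boundaries in higher dimensions.
{\em Acta Math.}, 139:155--184, 1977.

\bibitem{C81} L.~A. Caffarelli.
A remark on the Hausdorff measure of a free boundary, and the convergence of
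coincidence sets. {\em Boll. Un. Mat. Ital. A (5)}, 18:109--113, 1981.

\bibitem{C98} L.~A. Caffarelli.
The obstacle problem revisited.
{\em J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{Du} F.~Duzaar.
Variational inequalities and harmonic mappings.
{\em J. Reine Angew. Math.}, 374:39--60, 1987.

\bibitem{DF} F.~Duzaar and M.~Fuchs.
Optimal regularity theorems for variational problems with obstacles.
{\em Manuscripta Math.}, 56:209--234, 1986.

\bibitem{ESW} S.~Eberle, H.~Shahgholian, and G.~S. Weiss.
The structure of the regular part of the free boundary close to singularities
in the obstacle problem. arXiv:2204.03337, 2022.

\bibitem{FKS} A.~Figalli, S.~Kim, and H.~Shahgholian.
Constraint maps with free boundaries: the obstacle case.
{\em Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{FRS} A.~Figalli, X.~Ros-Oton, and J.~Serra.
Generic regularity of free boundaries for the obstacle problem.
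{\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 132:181--292, 2020.

\bibitem{FS} A.~Figalli and J.~Serra.
On the fine structure of the free boundary for the classical obstacle problem.
{\em Invent. Math.}, 215:311--366, 2019.

\bibitem{Kim} Sunghoon Kim.
Generic regularity for the classical obstacle problem in dimension five.
arXiv:2611.39276, 2026.

\bibitem{MOV} J.~Mateu, J.~Orobitg, and J.~Verdera.
Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal
mappings. {\em J. Math. Pures Appl.}, 91:402--431, 2009.

\bibitem{Mo03} R.~Monneau.
On the number of singularities for the obstacle problem in two dimensions.
{\em J. Geom. Anal.}, 13:359--389, 2003.

\bibitem{Mo09} R.~Monneau.
Pointwise estimates for Laplace equation. Applications to the free boundary of
the obstacle problem with Dini coefficients.
{\em J. Fourier Anal. Appl.}, 15:279--335, 2009.

\bibitem{PSU} A.~Petrosyan, H.~Shahgholian, and N.~Uraltseva.
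{\em Regularity of free boundaries in obstacle-type problems}.
Graduate Studies in Mathematics 136, American Mathematical Society, 2012.

\bibitem{Sch} D.~G. Schaeffer.
Some examples of singularities in a free boundary.
{\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:133--144, 1977.

\bibitem{St} E.~M. Stein.
{\em Singular integrals and differentiability properties of functions}.
Princeton University Press, 1970.

\bibitem{We} G.~S. Weiss.
A homogeneity improvement approach to the obstacle problem.
{\em Invent. Math.}, 138:23--50, 1999.

\end{thebibliography}
\end{document}
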